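\documentclass{amsart}

\usepackage{mathtools,amsfonts,amsthm,amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\mres}{\llcorner}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Helfrich's energy from Ohta-Kawasaki]{Helfrich's energy as the limit of the\\ Ohta-Kawasaki energy for amphiphiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
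We derive Helfrich's bending energy from a model for amphiphiles in which a perimeter competes with a Coulomb energy. This limit was conjectured in [Q.~Du, J.~M.~Scott, and Z.~Xu, arXiv:2401.05679]. We establish it in every dimension, for all ratios of head volume to tail volume in an interval around one. Sequences of bounded energy converge to integral curvature varifolds and obey a sharp lower bound, which is attained at every smooth closed hypersurface. The proof rests on a calibration, a rigidity estimate for Hessians, and the compactness of varifolds.

\medskip

\noindent \textbf{Math.\ Subject Classification}: 49J45, 49Q20, 49Q10, 74K15, 82D60
\end{abstract}

\maketitle

\section{Introduction}

An amphiphilic molecule consists of a hydrophilic head bound to a hydrophobic tail. In water such molecules assemble into bilayers, which are thin sheets that resist bending. On large scales these sheets are described by Helfrich's energy \cite{Helfrich}, a quadratic form in the principal curvatures. Du, Scott, and Xu \cite{DSX} studied a model of Ohta-Kawasaki type \cite{OK} in which no sheet is prescribed, see \eqref{eq:F} below. It has two terms: (i) the perimeter of the region filled by the tails, and (ii) a Coulomb energy which keeps heads and tails together. Up to scaling, its only parameter besides the total mass is the ratio $\zeta$ of the volume of the heads to that of the tails.

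\medskip

In this paper we show that Helfrich's energy is the $\Gamma$-limit of this model for all $\zeta$ in an interval around $1$. The limit is the subject of \cite[Conjectures 3.7 and 3.8]{DSX}. Assuming that it is a quadratic form in the curvatures, the authors computed its moduli from spherical and cylindrical configurations \cite[Proposition 3.10]{DSX}. We prove compactness and the lower bound with exactly these moduli, for arbitrary sequences and in any dimension, and we construct recovery sequences. We do not reach the whole range of $\zeta$ in the conjecture, see Remark \ref{rem:scope}.

\medskip

The starting point is an identity which, for $\zeta=1$, writes the excess energy as a sum of non-negative terms. For $\zeta\neq1$ each of the two monolayers has a spontaneous curvature. The identity then contains an additional term which is \emph{linear} in the curvature, and hence a priori much larger than the bending energy. The contributions of the two monolayers cancel, but only after integration across the membrane, and the electric field vanishes just where the monolayers meet. We prove a rigidity estimate across this degenerate set. It produces a smooth mid-surface and turns the linear term into an explicit quadratic form, which supplies the missing part of the moduli.

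\medskip

Let us mention the closest earlier work. Peletier and R\"oger \cite{PR} introduced the analogous model with the $1$-Wasserstein distance in place of the Coulomb energy and proved its convergence to the elastica energy in the plane. In three dimensions, Lussardi, Peletier, and R\"oger \cite{LPR} obtained a lower estimate and a recovery sequence and conjectured the $\Gamma$-limit. These proofs decompose the problem along transport rays, which are not available here. Coulombic models for blends were analyzed by van Gennip and Peletier \cite{vGP}, and bulk minimizers of the Ohta-Kawasaki energy by Alberti, Choksi, and Otto \cite{ACO}. The global minimality of lamellae in the bulk has recently been established by Reggiani \cite{Reggiani} and, with a calibration, in \cite{Calib}. Our Lemma \ref{lem:identity} is a calibration argument as well, in the tradition of the entropies of Jin and Kohn \cite{JK}, and we do not claim this device as new. For phase-field approximations of bending energies, in which a curvature term is present from the start, see \cite{RS,BM}.

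\medskip

We state Theorem \ref{thm} in \S\ref{sec:result}. The energy identity and the treatment of the linear term are in \S\ref{sec:apriori}. In \S\ref{sec:compactness} we construct the limit varifold, and in \S\ref{sec:convergence} we prove the lower and upper bounds. The rigidity estimate is proved in \S\ref{sec:rigidity}.

\section{Statement of the main result}\label{sec:result}

Let $d\ge2$ and $\zeta>0$. A pair of bounded, disjoint, measurable sets $U,V\subset\R^d$ (tails and heads) is \emph{admissible} if $U$ has finite perimeter $P(U)$ and $|V|=\zeta|U|$. Let $\psi$ be the Newtonian potential with
\[
\Delta\psi=q:=\chi_U-\zeta^{-1}\chi_V .
\]
Then $\psi\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $\nabla\psi=O(|x|^{-d})$ at infinity. The energy is
\begin{equation}\label{eq:F}
\F_\eps(U,V):=P(U)+\frac{k}{\eps^3}\int|\nabla\psi|^2\,dx,\qquad k:=\frac{3}{2(1+\zeta)} .
\end{equation}
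A flat bilayer with $U=\{|x_d|<\alpha\eps\}$ has energy $2+\alpha^3$ per unit area. Its energy per volume of $U$ is least for $\alpha=1$, where it equals $3/(2\eps)$. We therefore consider
\[
\G_\eps(U,V):=\frac1{\eps^2}\Big(\F_\eps(U,V)-\frac3{2\eps}|U|\Big).
\]

For a unit vector $v$ let $\Pi_v:=I-v\otimes v$. Let $\mu=\vartheta\,\Hm^{d-1}\mres\Gamma$ be a Radon measure, with $\Gamma$ countably rectifiable and $\vartheta$ integer-valued, and let $n$ be a unit normal of $\Gamma$. Following Hutchinson \cite{Hutchinson}, we call $\mu$ an \emph{integral curvature varifold} if there is a field $A\in L^2(\mu)$ of symmetric matrices with $An=0$ such that, with $H:=\tr A$,
\begin{equation}\label{eq:curv}
\int\Big((\Pi_n\nabla_x\phi)_i-(A_{ij}n_l+A_{il}n_j)\,\partial_{\Pi_{jl}}\phi-Hn_i\,\phi\Big)(x,\Pi_n)\,d\mu=0
\end{equation}
for all $i$ and all $\phi\in C^1_c(\R^d\times\R^{d\times d})$. Repeated indices are summed. The tensor $A\otimes n$ is uniquely determined, and on a smooth hypersurface $A=\nabla n$ is the second fundamental form. The limit energy density is
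\begin{equation}\label{eq:W}
W(A):=\frac{1+4\zeta+\zeta^2}{15}\,H^2+\frac{4-4\zeta-\zeta^2}{5}\,K,\qquad K:=\frac12\big(H^2-|A|^2\big).
\end{equation}
For $d=3$, $K$ is the Gauss curvature, and for $d=2$ it vanishes.

\begin{theorem}\label{thm}
For every $d\ge2$ there is $\delta_*>0$ such that the following holds whenever $|\zeta-1|\le\delta_*$. We have $\G_\eps\ge0$ on all admissible pairs, and for every $m>0$:
\begin{enumerate}[(i)]
\item Let $(U_\eps,V_\eps)$ be admissible, $\eps\downarrow0$, with $|U_\eps|=2\eps m$ and $\sup_\eps\G_\eps(U_\eps,V_\eps)<\infty$. Then a subsequence of $\mu_\eps:=\frac1{2\eps}\chi_{U_\eps}dx$ converges weakly, as Radon measures, to an integral curvature varifold $\mu$, and
\begin{equation}\label{eq:liminf}
\int W(A)\,d\mu\le\liminf_{\eps\downarrow0}\G_\eps(U_\eps,V_\eps).
\end{equation}
\item Let $\Gamma$ be a smooth, closed, embedded hypersurface of area $m$. Then there are admissible pairs with $|U_\eps|=2\eps m$ such that $\mu_\eps\rightharpoonup\Hm^{d-1}\mres\Gamma$ and
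\[
\lim_{\eps\downarrow0}\G_\eps(U_\eps,V_\eps)=\int_\Gamma W(A)\,d\Hm^{d-1}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In particular, flat bilayers have the least energy per unit mass. With $\eps=(3/(1+\zeta))^{1/3}\rho$, and with the mean curvature taken to be the average of the principal curvatures, \eqref{eq:W} gives the moduli $\lambda_1,\lambda_2$ of \cite[Proposition 3.10]{DSX}.
\end{remark}

\begin{remark}\label{rem:scope}
For $d=3$ the conjecture in \cite{DSX} concerns all $\zeta$ between $2\sqrt2-2$, where the coefficient of $K$ changes sign, and about $1.82$, where cylindrical micelles become cheaper than bilayers. Our $\delta_*$ is not explicit, and the rest of this range remains open. The theorem identifies the $\Gamma$-limit at smooth hypersurfaces. At singular varifolds we prove only the lower bound.
\end{remark}

Throughout, $\zeta\in[0.9,1.1]$. The constants $c,C>0$ and those hidden in $\lesssim$ and $O(\cdot)$ depend only on $d$, unless they refer to a given sequence or test function. The letter $\omega$ denotes a modulus of continuity which depends only on $d$. We write $\partial U$ for the reduced boundary and $\nu$ for the outer normal. Integrals over hypersurfaces are taken with respect to $\Hm^{d-1}$.

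\section{A priori estimates}\label{sec:apriori}

Since $\G_\eps(U,V)=\eps^{d-3}\G_1(U/\eps,V/\eps)$, we take $\eps=1$ in this section. Let $O:=\R^d\setminus(U\cup V)$ and
\[
z:=\nabla\psi,\quad r:=|z|,\quad e:=\frac zr,\quad M:=\nabla^2\psi,\quad N:=\Pi_eM\Pi_e,\quad b:=\Pi_eMe,\quad s:=\tr N .
\]
On $\{r=0\}$ we have $M=0$ a.e., and we let $e$ be any fixed unit vector. Almost everywhere,
\begin{equation}\label{eq:frame}
\begin{gathered}
M=(q-s)\,e\otimes e+b\otimes e+e\otimes b+N,\\
\nabla r=(q-s)e+b,\qquad r\nabla e=N+b\otimes e .
\end{gathered}
\end{equation}
Let $r_1:=6/5$, $g(r):=r-r^3/3$ for $r\le r_1$, and $g(r):=g(r_1)$ for $r>r_1$. With $g'$ the left derivative, set
\begin{gather*}
F:=g(r)e,\qquad w:=\frac gr-g',\qquad a:=\frac1{r^2}\int_0^r\rho\,w(\rho)\,d\rho,\\
R:=w|b|^2+a|N|^2+(w-a)s^2 .
\end{gather*}
For $r\le r_1$ we have $w=\frac23r^2$ and $a=\frac16r^2$, so that
\[
R=r^2\big(\tfrac23|b|^2+\langle N,N\rangle\big),\qquad\text{where}\quad\langle A,B\rangle:=\tfrac16A:B+\tfrac12\tr A\,\tr B .
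\]
For $r>r_1$ we have $w=0.624/r$ and $w-a=0.4032/r^2$. In both cases
\begin{equation}\label{eq:R}
R\gtrsim\min\{r^2,r^{-1}\}\big(|N|^2+|b|^2\big),\qquad(ws)^2\le\min\{r^2,2\}\,R .
\end{equation}
Finally, let $\xi:=\min\{r,2\}-1$. Then $1-\frac32g$ is comparable to $\xi^2$, and
\begin{equation}\label{eq:slack}
1-\tfrac32F\cdot\nu=\big(1-\tfrac32g\big)+\tfrac34g\,|e-\nu|^2,\qquad1-\tfrac32g=\tfrac32\xi^2+\tfrac12\xi^3\quad\text{if }r\le r_1 .
\end{equation}

\begin{lemma}[Energy identity]\label{lem:identity}
With $\I:=\int_Uws\,dx$, every admissible pair satisfies
\begin{equation}\label{eq:identity}
\begin{split}
\G_1={}&\int_{\partial U}\big(1-\tfrac32F\cdot\nu\big)+k\int\Big(\zeta^2R+(r^2-1)\chi_{\{r>r_1\}\setminus O}+(r^2-\zeta ws)\chi_O\Big)dx\\
&+\tfrac32(1-\zeta)\,\I .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For smooth $\psi$ we have $\Div(qz-Mz)=q^2-|M|^2$ and $qz-Mz=r(se-b)$. By \eqref{eq:frame} and $2a+ra'=w$,
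\[
\Div\big(a(r)(qz-Mz)\big)=w\big((q-s)s-|b|^2\big)+a\big(s^2-|N|^2\big)=wqs-R .
\]
Hence $\int wqs=\int R$. To justify this for our $\psi$, first replace $a$ by a smooth function and mollify $\psi$. Then remove the smoothing of $a$. The jump of $a'$ is harmless, because $\nabla r=0$ a.e.\ on $\{r=r_1\}$.

Next, $\Div F=g'q+ws$ and $\int\Div F=0$. The function $\sigma:=(1+\zeta)\chi_U-\zeta$ satisfies $\sigma q=\chi_{U\cup V}$ and $\sigma=\zeta^2q+(1-\zeta^2)\chi_U-\zeta\chi_O$. Therefore
\[
\frac32\int_{\partial U}F\cdot\nu=k\int\sigma\Div F=k\Big(\int_{U\cup V}g'+\zeta^2\int R+(1-\zeta^2)\,\I-\zeta\int_Ows\Big).
\]
We conclude by $\frac32|U|=k|U\cup V|$ and $g'+r^2-1=(r^2-1)\chi_{\{r>r_1\}}$.
\end{proof}

By \eqref{eq:R} we have $\zeta|ws|\le\frac12(r^2+\zeta^2R)$. So the first line of \eqref{eq:identity} is comparable to the total mass of the \emph{defect measure}
\[
\D:=\big(\xi^2+|e-\nu|^2\big)\,\Hm^{d-1}\mres\partial U+\big(R+r^2\chi_{O\cup\{r>r_1\}}\big)\,dx .
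\]

To obtain the sharp constants we also measure the defect relative to a prescribed, slowly varying curvature. Let $\mathbf B=(\mathbf B_{ijl})$ be a $C^1$ tensor field, symmetric in $i,j$, with
\[
|\mathbf B|\le\lambda,\qquad|\nabla\mathbf B|\le\lambda^2,\qquad\text{where }0\le\lambda\le\lambda_0(d)\ll1 .
\]
For a unit vector $v$ put $B_v:=\Pi_v(\mathbf Bv)\Pi_v$, and let $\xi^*:=\frac13(\zeta-1)\tr B_e$. Let $R_B$ be obtained from $R$ by replacing $N$ with $N-rB_e$ on $\{r\le r_1\}$, also in $s=\tr N$. Define
\[
\X:=\big((\xi-\xi^*)^2+|e-\nu|^2\big)\,\Hm^{d-1}\mres\partial U+\big(R_B+r^2\chi_{O\cup\{r>r_1\}}\big)\,dx .
\]
The choice $\mathbf B=0$, $\lambda=0$ gives $\X=\D$. The surface density of $\X$ is $\gtrsim1$ wherever $3F\cdot\nu<1$. So for continuous, compactly supported $0\le\phi\in W^{1,p}$,
\begin{equation}\label{eq:trace}
\int_{\partial U}\phi\le3\int_U\Div(\phi F)\,dx+C\,(\sup\phi)\,\X(\{\phi>0\}).
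\end{equation}
Since $|\Div F|\lesssim1+R_B$, it follows that for all $x$
\begin{equation}\label{eq:local}
\begin{gathered}
P(U;B_1(x))\lesssim1+\X(B_2(x)),\\
\D(B_1(x))\lesssim\X(B_2(x))+\lambda^2,\qquad\X(B_1(x))\lesssim\D(B_2(x))+\lambda^2 .
\end{gathered}
\end{equation}

Let $t_0$ be the odd function with $t_0(\tau)=\tau$ on $[0,1]$ and $t_0(\tau)=(1-(\tau-1)/\zeta)_+$ for $\tau\ge1$. It is the field of the optimal flat bilayer.

\begin{lemma}[Vanishing defect]\label{lem:flat}
Let $(U_j,V_j)$ be admissible for ratios $\zeta_j\to\zeta$, with $\D_j(B_{100})\to0$. Along a subsequence, locally in $B_{100}$, we have $z_j\to z$ uniformly, $\chi_{U_j}\to\chi_U$ in $L^1$, and $|\nabla\chi_{U_j}|\rightharpoonup|\nabla\chi_U|$. In $B_{50}$ the limit consists of disjoint slabs $\{|\tau_i|<1+\zeta\}$, with $\tau_i$ affine and $|\nabla\tau_i|=1$. In the $i$-th slab $z=t_0(\tau_i)\nabla\tau_i$, outside the slabs $z=0$, and $U=\bigcup_i\{|\tau_i|<1\}$.
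\end{lemma}

\begin{proof}
The fields $z_j$ are bounded in $L^2$ and have bounded divergence. Hence they are bounded in $W^{1,p}_{\rm loc}$, and the perimeters are locally bounded by \eqref{eq:local}. This gives the first two convergences, and $r\le r_1$. Since $|\nabla\chi_{U_j}|+\frac32F_j\cdot\nabla\chi_{U_j}\to0$ and $|F|\le\frac23$, lower semicontinuity gives the third one. It also gives $\frac32F\cdot\nu=1$ on $\partial U$, that is, $r=1$ and $\nu=e$ there. As $\Div z=1$ on $U$, the set $U\cap\{r=0\}$ is null.

Locally in $\{r>0\}$ we have $\chi_{O_j},N_j,b_j\to0$ in $L^2$. So on each component of $\{r>0\}$ the vector $e$ is constant, and $r$ is a function of $x\cdot e$ with slope $1$ in $U$ and $-1/\zeta$ outside $U$. The component is a union of full sections $\{x\cdot e=\text{const}\}\cap B_{100}$. The slope can change only from $1$ to $-1/\zeta$, and only where $r=1$. Because $r\le r_1$, a component which meets $B_{60}$ must be of the form $\{0<\tau<1+\zeta\}$ with $z=t_0(\tau)\nabla\tau$. Near $\{\tau=0\}$ we have $r<1$, so $U$ has no boundary there and $\Delta\psi=1$. By analyticity $z=\tau\nabla\tau$ on both sides, which yields the other half of the slab.
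\end{proof}

We now construct a mid-surface. Fix a small $\delta=\delta(d)>0$, and call $x$ \emph{bad} if $\D(\bar B_{100}(x))\ge\delta$. Let $\bar z:=\varphi*z$ and $\bar M:=\nabla\bar z$, where $\varphi$ is a radial mollifier supported in $B_{1/10}$. Let $S$ be the set of points which are not bad, at which $\tr\bar M>\frac12$, and at which $\bar z$ is orthogonal to the top eigenvector of $\bar M$. For a limit in Lemma \ref{lem:flat} the last two conditions describe exactly the planes $\{\tau_i=0\}$, and they do so transversally. So for small $\delta$, away from the bad points, $S$ consists of smooth sheets which are $C^3$-close to planes and at distance at least $3.5$ from each other.

Let $\eta_0$ be smooth with $0\le\eta_0\le1$ and $|\nabla\eta_0|\lesssim1$. We take $\eta_0=0$ within distance $20$ of the bad points and $\eta_0=1$ beyond distance $30$. Put $S':=S\cap\operatorname{supp}\eta_0$. Near $S'$ let $\tau$ be the signed distance to $S$ and $\pi$ the nearest point projection, and set
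\[
n:=\nabla\tau,\qquad A:=\nabla n,\qquad H:=\tr A,\qquad t:=z\cdot n,\qquad y:=z-tn .
\]
The sign of $\tau$ is chosen locally, and nothing that we integrate depends on it. Let $\eta:=\eta_0(\pi x)\,\eta_1(\tau)$, extended by zero, where $\eta_1$ is a smooth even cutoff which equals $1$ on $[-1.2,1.2]$ and is supported in $(-1.25,1.25)$. Note that $r\le1.1$ on the support of $\eta$. We claim that
\begin{equation}\label{eq:exceptional}
|U\cap\{\eta\ne1\}|+\Hm^{d-1}\big((\partial U\cup S')\cap\{\eta\ne1\}\big)\lesssim\X(\R^d).
\end{equation}
Indeed, by \eqref{eq:local} every bad point has $\X(B_{102}(x))\gtrsim1$. So the $40$-neighborhood of the bad points is covered by $\lesssim\X(\R^d)$ unit balls, on which we use \eqref{eq:local} again. Any other point $x$ with $\eta(x)\neq1$ has distance at least $1.2$ from $S$. By Lemma \ref{lem:flat}, $r\le0.95$ on $B:=B_{1/20}(x)$, and $U$ fills less than half of $B$. Hence $|U\cap B|\lesssim P(U;B)\lesssim\X(B)$, and a covering argument gives \eqref{eq:exceptional}.

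For $p\in S'$ let $T_p:=\{|\tau|<1.25,\ \pi(x)\in B_1(p)\}$ and
\[
\varrho_p:=\X(B_{102}(p))^{1/2}+\lambda^2,\qquad\theta_p:=\varrho_p+\lambda .
\]
By \eqref{eq:local}, $\theta_p$ is small and $\D(B_{100}(p))\lesssim\theta_p^2$. So Lemma \ref{lem:flat} implies, for Lipschitz functions $f$ supported in $S\cap B_1(p)$ and for $\gamma(t)\in\{1,t^4\}$,
\begin{equation}\label{eq:equi}
\Big|\int_U\eta_1\gamma(t)f\circ\pi-\int_{-1}^1\gamma\int_Sf\Big|+\Big|\int_{\partial U}\eta_1f\circ\pi-2\int_Sf\Big|\le\omega(\theta_p)\|f\|_{W^{1,\infty}} .
\end{equation}
The next lemma is proved in \S\ref{sec:rigidity}.

\begin{lemma}[Rigidity]\label{lem:rigidity}
For every $p\in S'$,
\[
\sup_{T_p}\big(|A-B_n|^2+|\nabla A|^2\big)+\int_{T_p}\big(|y|^2+|\nabla y|^2\big)\,dx+\int_{\partial U\cap T_p}|y|^2\lesssim\varrho_p^2 .
\]
In particular $|A|\lesssim\theta_p$ on $T_p$.
\end{lemma}

We sum these estimates over a maximal $\frac12$-separated set of points $p_j\in S'$, using a partition of unity on $S'$ subordinate to the balls $B_1(p_j)$. There are $\lesssim P(U)$ such points. Let $\Err$ denote any quantity with
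\[
|\Err|\lesssim\X(\R^d)+\omega(\lambda)\lambda^2P(U).
\]
Then $\sum_j\varrho_{p_j}^2=\Err$. Distinguishing the cases $\varrho_{p_j}\ge\lambda$ and $\varrho_{p_j}<\lambda$, we see that also $\sum_j\omega(\theta_{p_j})\theta_{p_j}^2=\Err$.

\begin{lemma}[The linear term]\label{lem:linear}
We have
\[
\I=\frac23\int_{\partial U}\xi\tr B_e+\int_S\eta\Big(\frac4{15}\big(2H^2-|A|^2\big)+\frac49(\zeta-1)\tr B_n\,(H-\tr B_n)\Big)+\Err .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:exceptional} and $|ws|\lesssim1+R_B$ we have $\I=\frac23\int_U\eta\,r^2s+\Err$. For the same reason, integrals over $U$ of bounded multiples of $\nabla\eta$ are $\Err$. Since $\partial_nn=0$ and $y\cdot n=0$,
\[
q=\partial_nt+tH+\Div y,\qquad n\cdot Mn=\partial_nt,\qquad y\cdot Mn=y\cdot\partial_ny .
\]
Moreover $y\cdot My$ and $y\cdot\nabla t=y\cdot Mn+y\cdot Ay$ are $O(|y|^2+|y||\nabla y|)$. Expanding $r^2s=r^2q-z\cdot Mz$ gives
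\begin{equation}\label{eq:rs}
r^2s=t^3H+t^2\Div y+O(|y|^2+|y||\nabla y|).
\end{equation}
For $f=t^2$ and for $f=t^3H$ we have
\begin{equation}\label{eq:divy}
\int_U\eta f\Div y=\int_{\partial U}\eta f\,y\cdot\nu-\int_Uy\cdot\nabla(\eta f)=\Err .
\end{equation}
This follows from Lemma \ref{lem:rigidity}, the bound on $y\cdot\nabla t$, and $r|y\cdot\nu|\le r|y||\nu-e|+|y|^2$. So $\I=\frac23\int_U\eta\,t^3H+\Err$.

In $U$ we have $q=1$. Together with $\partial_nH=-|A|^2$ this gives
\[
\Div\big((t^4-1)Hn\big)=4t^3H\,(1-tH-\Div y)+(t^4-1)\big(H^2-|A|^2\big).
\]
We integrate against $\eta\chi_U$ and use \eqref{eq:divy} once more:
\begin{equation}\label{eq:sixI}
6\,\I=\int_{\partial U}\eta\,(t^4-1)H\,n\cdot\nu+\int_U\eta\Big(4t^4H^2+(1-t^4)\big(H^2-|A|^2\big)\Big)+\Err .
\end{equation}
On $T_p$ we have $A=A\circ\pi+O(\theta_p^2)$. By \eqref{eq:equi} the second integral equals $\frac85\int_S\eta\,(2H^2-|A|^2)+\Err$.

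In the first integral, the part of $\partial U$ where $|\xi|>\frac14$ has area $\lesssim\X(\R^d)$. On the rest we orient $n$ so that $t\ge0$. Then $|n-e|\lesssim|y|$ and
\[
(t^4-1)\,n\cdot\nu=4\xi+O\big(\xi^2+|y|^2+|e-\nu|^2\big).
\]
Multiplied by $H$, the remainder contributes $O(\theta_p^3)$ on $T_p$. Now write
\[
\xi H=\xi\tr B_e+(\xi-\xi^*)(H-\tr B_e)+\xi^*(H-\tr B_e).
\]
Since $|H-\tr B_e|\lesssim\varrho_p+\lambda|y|$, the middle term contributes $\Err$. Up to $O(\theta_p^2|y|+\theta_p^3)$, the last term is the value of $\frac13(\zeta-1)\tr B_n\,(H-\tr B_n)$ at $\pi(x)$. By \eqref{eq:equi} and \eqref{eq:exceptional}, the first integral in \eqref{eq:sixI} therefore equals
\[
4\int_{\partial U}\xi\tr B_e+\frac83(\zeta-1)\int_S\eta\tr B_n\,(H-\tr B_n)+\Err .\qedhere
\]
\end{proof}

For $\mathbf B=0$ and $\lambda=0$, Lemmas \ref{lem:rigidity} and \ref{lem:linear} give $\int_{S'}|A|^2+|\I|\lesssim\D(\R^d)$. Inserting this into \eqref{eq:identity} we obtain the following.

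\begin{corollary}\label{cor:coercive}
If $|\zeta-1|$ is sufficiently small, then $\int_{S'}|A|^2\lesssim\D(\R^d)\lesssim\G_1(U,V)$ for all admissible pairs. In particular $\G_\eps\ge0$.
\end{corollary}

\section{Compactness}\label{sec:compactness}

Let $(U_\eps,V_\eps)$ be as in Theorem \ref{thm}(i). We apply \S\ref{sec:apriori} to $(U,V):=(U_\eps/\eps,V_\eps/\eps)$ and omit the index $\eps$. By Corollary \ref{cor:coercive} and the definition of $\G_\eps$,
\begin{equation}\label{eq:bounds}
\D(\R^d)+\int_{S'}|A|^2\lesssim\eps^{3-d},\qquad P(U)+\int r^2\,dx\lesssim\eps^{1-d}.
\end{equation}
Let $h:=\min\{r,r_1\}^4$. For $\phi\in C^1_c(\R^d\times\R^{d\times d})$ we write $\Phi_v:=\phi(\eps x,\Pi_v)$, and in integrals with respect to $\mu$ we evaluate $\phi$ at $(x,\Pi_n)$.

\begin{lemma}[Compactness]\label{lem:compactness}
There are a subsequence and an integral curvature varifold $\mu$ such that $\mu_\eps\rightharpoonup\mu$ and, for all $\phi$,
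\begin{align}
\eps^{d-1}\int_S\eta\,\Phi_n&\to\int\phi\,d\mu,&\eps^{d-2}\int_S\eta\,\Phi_n\,A\otimes n&\to\int\phi\,A\otimes n\,d\mu,\label{eq:convS}\\
\eps^{d-1}\int_{\partial U}\Phi_e&\to2\int\phi\,d\mu,&\eps^{d-1}\int h\,\Phi_e\,dx&\to\frac25(1+\zeta)\int\phi\,d\mu .\label{eq:convU}
\end{align}
\end{lemma}

\begin{proof}
We use \S\ref{sec:apriori} with $\mathbf B=0$. By the coarea formula and \eqref{eq:exceptional}, there is a regular value $\kappa\in(0,1)$ of $\eta_0|_S$ such that $\Sigma:=S\cap\{\eta_0>\kappa\}$ satisfies $\Hm^{d-2}(\partial\Sigma)\lesssim\eps^{3-d}$. The hypersurfaces $\eps\Sigma$ have bounded area and bounded second fundamental form in $L^2$, and their boundaries have measure $O(\eps)$. Integral varifolds with bounded mass and bounded first variation are compact \cite[Theorem 6.4]{Allard}. So a subsequence converges to an integral varifold, whose weight we call $\mu$.

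By the $L^2$ bound, the tensors $A\otimes n$ of $\eps\Sigma$ converge weakly, against test functions of $(x,\Pi)$, to a tensor in $L^2(\mu)$. The limit has again the form $A\otimes n$ with $A$ symmetric and $An=0$, since these are linear constraints with coefficients continuous in $\Pi$. On $\eps\Sigma$ the identity \eqref{eq:curv} holds up to a boundary term $O(\eps)$, so it holds for $\mu$. By \eqref{eq:exceptional} we may replace $\chi_\Sigma$ by $\eta$, and \eqref{eq:convS} follows.

There are $\lesssim\eps^{1-d}$ points $p_j$, and $\sum_j\theta_{p_j}^2\lesssim\eps^{3-d}$. Hence $\eps^{d-1}\sum_j\omega(\theta_{p_j})\to0$. So \eqref{eq:exceptional} and \eqref{eq:equi} give $\mu_\eps\rightharpoonup\mu$. They also give the first limit in \eqref{eq:convU}, because $|\Pi_e-\Pi_n|\lesssim|y|+|\xi|$ on $\partial U\cap T_p$.

For the second limit let $\tilde h:=\frac15\min\{r,r_1\}^5$. By \eqref{eq:frame} and \eqref{eq:R},
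\[
\Div(\tilde h\,\Phi_e\,e)=q\,r^4\chi_{\{r\le r_1\}}\Phi_e+O\big(r\sqrt R+\eps r^2\big),
\]
and on $\partial U$ we have $\tilde h\,e\cdot\nu=\frac15+O(|\xi|+|e-\nu|)$. We integrate over $U$ and over its complement. By \eqref{eq:bounds} the remainders, and the contributions of $O$ and $\{r>r_1\}$, are $O(\eps^{2-d})$. Up to errors of this size, both $\int_Uh\,\Phi_e$ and $\zeta^{-1}\int_{\R^d\setminus U}h\,\Phi_e$ equal $\frac15\int_{\partial U}\Phi_e$.
\end{proof}

\section{Convergence}\label{sec:convergence}

\begin{proof}[Proof of Theorem \ref{thm}]
Non-negativity is contained in Corollary \ref{cor:coercive}. For (i) we pass to a subsequence which attains the lower limit in \eqref{eq:liminf}, and then to the subsequence of Lemma \ref{lem:compactness}.

\smallskip

\noindent\emph{Step 1: The curvature seen by the field.} We claim that
\begin{equation}\label{eq:convN}
\eps^{d-2}\int h\,\Phi_e\,\frac{N\otimes e}r\,dx\to\frac25(1+\zeta)\int\phi\,A\otimes n\,d\mu .
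\end{equation}
By \eqref{eq:frame},
\[
\beta:=\frac1h\Div(h\Pi_e)=\frac{h'}h\,b-\frac{se+b}r,\qquad(\Pi_e\nabla)_i(\Pi_e)_{jl}=-\frac{N_{ij}e_l+N_{il}e_j}r .
\]
By \eqref{eq:R} we have $\int h\,(|\beta|^2+|N|^2/r^2)\lesssim\eps^{3-d}$. So, along a further subsequence, $\beta/\eps$ and $N\otimes e/(\eps r)$ have weak limits $\tilde\beta$ and $\tilde A\otimes n$ in $L^2(\mu)$ with respect to the second family of measures in \eqref{eq:convU}. Here $\tilde A$ is symmetric and $\tilde An=0$. Passing to the limit in $\eps^{d-2}\int\Div(h\Phi_e\Pi_e)\,dx=0$ gives \eqref{eq:curv} with $\tilde A$ in place of $A$ and $\tilde\beta$ in place of $-Hn$.

We subtract the two identities. Test functions $\phi=\phi(x)$ show that $\tilde\beta=-Hn$. Test functions $\phi(x)\Pi_{jl}$ then show that $(\tilde A-A)_{ij}n_l+(\tilde A-A)_{il}n_j=0$. Contracting with $n_l$ gives $\tilde A=A$.

\smallskip

\noindent\emph{Step 2: Proof of the lower bound \eqref{eq:liminf}.} Fix a tensor field $\mathbf B^0\in C^1_c$, symmetric in its first two indices. We apply \S\ref{sec:apriori} to $\mathbf B(x):=\eps\mathbf B^0(\eps x)$, with $\lambda$ a multiple of $\eps$. In this step $c$ and $C$ depend only on $d$.

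On $\partial U$ we have $(1-\zeta)\tr B_e=-3\xi^*$. Treating separately the cases where $|\xi|$ is below or above a large multiple of $\lambda$, we obtain from \eqref{eq:slack}
\[
1-\tfrac32F\cdot\nu+(1-\zeta)\,\xi\tr B_e\ge c\big((\xi-\xi^*)^2+|e-\nu|^2\big)-\tfrac16(1-\zeta)^2(\tr B_e)^2-C\lambda^3 .
\]
On $\{r\le r_1\}$ we have
\[
R=R_B+h\big(2\langle N/r,B_e\rangle-\langle B_e,B_e\rangle\big).
\]
On $O\cup\{r>r_1\}$ the last term is $O(\lambda(R+r^2))$, and the bulk integrand in \eqref{eq:identity} is $\gtrsim R_B+r^2$. Finally, let
\[
Q(A,B):=\tfrac25(1-\zeta)\,(2\tr A\,\tr B-A:B).
\]
By Lemma \ref{lem:rigidity}, $Q(A,A)=2Q(A,B_n)-Q(B_n,B_n)+O(|1-\zeta|\varrho_p^2)$ on $T_p$. We insert these three relations and Lemma \ref{lem:linear} into \eqref{eq:identity}. By \eqref{eq:bounds}, the terms $\lambda\D(\R^d)$, $\lambda^3P(U)$, and $\omega(\lambda)\lambda^2P(U)$ are $o(\eps^{3-d})$. Hence
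\begin{align*}
\G_1(U,V)\ge{}&\big(c-C|1-\zeta|\big)\,\X(\R^d)-o(\eps^{3-d})\\
&+k\zeta^2\int h\big(2\langle N/r,B_e\rangle-\langle B_e,B_e\rangle\big)dx-\frac{(1-\zeta)^2}6\int_{\partial U}(\tr B_e)^2\\
&+\int_S\eta\Big(2Q(A,B_n)-Q(B_n,B_n)-\frac23(1-\zeta)^2\tr B_n\,(H-\tr B_n)\Big).
\end{align*}
We choose $\delta_*$ so small that Corollary \ref{cor:coercive} applies and the first term is non-negative. This choice does not depend on $\mathbf B^0$. We multiply by $\eps^{d-3}$ and use \eqref{eq:convS}, \eqref{eq:convU}, and \eqref{eq:convN}. The result is
\[
\liminf_{\eps\downarrow0}\G_\eps(U_\eps,V_\eps)\ge\int\big(2W(A,B^0_n)-W(B^0_n,B^0_n)\big)\,d\mu,
\]
where
\[
W(A,B):=\tfrac35\zeta^2\langle A,B\rangle+Q(A,B)-\tfrac13(1-\zeta)^2\tr A\,\tr B .
\]
Expanding, we find
\[
W(A,A)=\frac{14-4\zeta-\zeta^2}{30}\,H^2-\frac{4-4\zeta-\zeta^2}{10}\,|A|^2,
\]
which is \eqref{eq:W}. Letting $\mathbf B^0\to A\otimes n$ in $L^2(\mu)$ proves (i).

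\smallskip

\noindent\emph{Step 3: The recovery sequence.} We work near $\Gamma/\eps$, on which $A=O(\eps)$ and $\nabla A=O(\eps^2)$. Let $\tau$ be the signed distance and $J:=\det(I+\tau A)$. As in \cite{PR,LPR} we use the mass coordinate $\mathfrak m:=\int_0^\tau J\,d\tau$, in which $dx=d\mathfrak m\,d\Hm^{d-1}$ and
\[
J=1+H\mathfrak m-\tfrac12|A|^2\mathfrak m^2+O(\eps^3),\qquad J^{-2}=1-2H\mathfrak m+(3H^2+|A|^2)\mathfrak m^2+O(\eps^3).
\]
With $\alpha_\pm:=1\pm\frac13(2+\zeta)H$, define
\[
U:=\{-\alpha_-<\mathfrak m<\alpha_+\},\qquad V:=\{-(1+\zeta)\alpha_-<\mathfrak m<(1+\zeta)\alpha_+\}\setminus U .
\]
This pair is admissible and $|U|=2m\eps^{1-d}$. For $U_\eps:=\eps U$ and $V_\eps:=\eps V$ we have $\mu_\eps\rightharpoonup\Hm^{d-1}\mres\Gamma$.

The field $\mathbf j:=J^{-1}\alpha_\pm t_0(\mathfrak m/\alpha_\pm)\,n$, where $\pm$ is the sign of $\mathfrak m$, has compact support and divergence $q$. Hence $\int|\nabla\psi|^2\le\int|\mathbf j|^2$. The two sheets of $\partial U$ are normal graphs of slope $O(\eps^2)$, so their area element is $J+O(\eps^4)$. For $i=0,1,2$, the moments $k\int_0^\infty t_0(\mathfrak m)^2\mathfrak m^i\,d\mathfrak m$ equal $\frac12$, $\frac18(3+\zeta)$, and $\frac1{20}(6+4\zeta+\zeta^2)$. Up to $O(\eps^3)$, the side $\mathfrak m>0$ therefore contributes to this upper bound for $\G_1$, per unit area,
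\[
1+H\alpha_+-\frac{|A|^2}2+\frac{\alpha_+^3}2-\frac{3+\zeta}4H\alpha_+^4+\frac{6+4\zeta+\zeta^2}{20}\big(3H^2+|A|^2\big)-\frac32\alpha_+ .
\]
This equals $\frac14(1-\zeta)H+\frac12W(A)+O(\eps^3)$. The other side contributes the same with $A$ replaced by $-A$. Hence $\limsup_\eps\G_\eps(U_\eps,V_\eps)\le\int_\Gamma W(A)$, and (i) gives the opposite inequality for the lower limit.
\end{proof}

\section{A rigidity estimate}\label{sec:rigidity}

The weight in $R$ degenerates in the middle of the membrane. We remove it with the following form of a classical argument of Domar \cite{Domar}.

\begin{lemma}\label{lem:domar}
Let $u\ge0$ be bounded, continuous, and subharmonic in a bounded open set $Z$. Let $f\ge0$ satisfy $|Z\cap\{f<\kappa\}|\le C_0\kappa$ for all $\kappa>0$. Then
\[
\sup_{x\in Z}\ \operatorname{dist}(x,\partial Z)^{5d}\,u(x)\le C(d,C_0)\int_Zf^4u\,dx .
\]
\end{lemma}

\begin{proof}
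Let the supremum be attained at $x_0$, and put $\sigma:=\operatorname{dist}(x_0,\partial Z)$. On $B_{\sigma/2}(x_0)$ we have $u\le2^{5d}u(x_0)$. The mean value inequality gives
\[
u(x_0)\lesssim\sigma^{-d}\Big(\kappa^{-4}\int_Zf^4u\,dx+C_0\,\kappa\,u(x_0)\Big).
\]
Choose $\kappa$ to be a small multiple of $\sigma^d/C_0$ and absorb the last term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigidity}]
We take $p=0$, omit the index $p$, and note that $\theta^2\lesssim\varrho$. We write $x=(x',x_d)$, and the indices $i,j$ run from $1$ to $d-1$. By Lemma \ref{lem:flat} we may rotate so that, in $\{|x'|<10,\ |x_d|<\frac32\}$, the configuration is as close as we wish to the flat bilayer with $\tau=x_d$. In Steps 1--3 we start from the cylinder $Z:=\{|x'|<10,\ |x_d|<0.9\}$ and shrink it finitely many times, always keeping $\{|x'|<5,\ |x_d|<0.6\}$.

\smallskip

\noindent\emph{Step 1: Removal of holes.} On $Z$ we have $r\le0.95$, so $|Z\setminus U|\lesssim P(U;Z)\lesssim\varrho^2$. Let $\psi_1$ be the Newtonian potential of $(q-1)\chi_Z$. Then $\|\nabla\psi_1\|_{H^1(Z)}\lesssim\varrho$, and $\nabla\psi_1$ is uniformly small. Put $\tilde z:=z-\nabla\psi_1$, $\tilde r:=|\tilde z|$, and $\tilde M:=\nabla\tilde z$. Then $\tr\tilde M=1$ and $\tilde z$ is harmonic. So on a smaller cylinder $\tilde z$ is close to $(0,x_d)$ in $C^6$. By the mean value property $\varphi*\tilde z=\tilde z$, whence $\bar z=\tilde z+O(\varrho)$ in $C^6$.

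The function $E(x,z):=r^3(B_e-(\tr B_e)\,e\otimes e)$ has Lipschitz constants $O(\lambda)$ in $z$ and $O(\lambda^2)$ in $x$. By \eqref{eq:frame} and the definition of $R_B$, the field $r^2M-z\otimes z-E(x,z)$ is $O(\varrho)$ in $L^2(Z)$. Hence
\begin{equation}\label{eq:poly}
\big\|\tilde r^2\tilde M-\tilde z\otimes\tilde z-E(x,\tilde z)\big\|_{L^2}\lesssim\varrho .
\end{equation}

\smallskip

\noindent\emph{Step 2: The Hessian is almost constant.} Let $\ell_1\le\dots\le\ell_d$ be the eigenvalues of $\tilde M$. We may assume that $\ell_d-\ell_i\ge\frac34$. The squared distance from $\tilde M$ to the rank-one orthogonal projections is $u:=|\tilde M|^2-2\ell_d+1$. Write the totally symmetric tensor $T:=\nabla\tilde M$ in an eigenframe of $\tilde M$. Since $\Delta\tilde M=0$,
\[
\Delta u=2|T|^2-4\sum_i\frac{\sum_jT_{ijd}^2+T_{idd}^2}{\ell_d-\ell_i}\ge\Big(2-\frac{16}9\Big)|T|^2 .
\]
Here we used that, by symmetry, the numerators add up to at most $\frac13|T|^2$.

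By \eqref{eq:poly} we have $\int\tilde r^4u\lesssim\theta^2$. Also $|\{\tilde r<\kappa\}|\lesssim\kappa$, because $\partial_d\tilde z_d\ge\frac12$. Lemma \ref{lem:domar} gives $u\lesssim\theta^2$. Testing the inequality for $\Delta u$ with a cutoff then gives $\int|\nabla\tilde M|^2\lesssim\theta^2$. We rotate slightly so that the vertical direction $n_0$ is the top eigenvector of $\tilde M(0)$. By harmonicity,
\[
\tilde M=n_0\otimes n_0+\mathcal E,\qquad\|\mathcal E\|_{C^5}\lesssim\theta,\qquad\mathcal E_{id}(0)=0 .
\]
The $(i,d)$ entries of \eqref{eq:poly} show that $\tilde z_i\tilde z_d=O(\theta)$ in $L^2$, so $\tilde z_i(0)=O(\theta)$. The condition $0\in S$ gives $\tilde z_d(0)=O(\varrho)$. Thus $\tilde z=x_dn_0+O(\theta)$.

\smallskip

\noindent\emph{Step 3: Expansion to the next order.} Let $B:=B_{n_0}(0)$. By Step 2,
\[
E(x,\tilde z)=x_d^3\big(B-(\tr B)\,n_0\otimes n_0\big)+O(\theta^2).
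\]
So the $(i,j)$ and $(i,d)$ entries of \eqref{eq:poly} read
\begin{equation}\label{eq:lin}
\|x_d^2(\mathcal E_{ij}-x_dB_{ij})\|_{L^2}+\|x_d(x_d\mathcal E_{id}-\tilde z_i)\|_{L^2}\lesssim\varrho .
\end{equation}
We apply Lemma \ref{lem:domar} to the square of the harmonic function $\mathcal E_{ij}-x_dB_{ij}$ and get $\mathcal E_{ij}=x_dB_{ij}+O(\varrho)$ in $C^5$. Since $\tr\mathcal E=0$, it follows that $\mathcal E_{dd}=-x_d\tr B+O(\varrho)$. Since $\partial_j\mathcal E_{id}=\partial_d\mathcal E_{ij}$ and $\partial_d\mathcal E_{id}=\partial_i\mathcal E_{dd}$, it follows that $\mathcal E_{id}=(Bx')_i+O(\varrho)$. The second term in \eqref{eq:lin} now gives $\tilde z_i(0)=O(\varrho)$. Altogether, in $C^5$,
\begin{equation}\label{eq:expansion}
\tilde z=\big(x_d+\tfrac12x'\cd Bx'-\tfrac12x_d^2\tr B\big)n_0+x_dBx'+O(\varrho),
\end{equation}
and the same holds for $\bar z$. The product of $\bar z$ with the top eigenvector of $\bar M$ is $\bar z_d+O(\theta^2)$ in $C^4$. So the sheet of $S$ through $0$ is a graph $x_d=-\frac12x'\cdot Bx'+O(\varrho)$, with error measured in $C^3$. Consequently
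\[
n=n_0+Bx'+O(\varrho)\quad\text{in }C^2\big(\{|x'|<4,\ |x_d|<1.4\}\big).
\]
This proves the bounds on $A-B_n$ and $\nabla A$. Together with \eqref{eq:expansion} and Step 1, it also gives $\|y\|_{H^1}\lesssim\varrho$ on $\{|x'|<4,\ |x_d|<0.6\}$.

\smallskip

\noindent\emph{Step 4: The outer part of the tube.} On $Z_\pm:=\{|x'|<4,\ 0.5<\pm x_d<1.4\}$ we have $0.4\le r\le1.1$. Hence $\|\nabla e-B_e\|_{L^2(Z_\pm)}\lesssim\varrho$ by \eqref{eq:frame}. So $v:=e\mp n$ satisfies
\[
\|\nabla v\|_{L^2(Z_\pm)}\lesssim\varrho+\lambda\|v\|_{L^2(Z_\pm)} .
\]
On $Z_\pm\cap\{|x_d|<0.6\}$ we have $|v|\lesssim|y|$. Poincar\'e's inequality and Step 3 give $\|v\|_{H^1(Z_\pm)}\lesssim\varrho$. Now $y=r\Pi_nv$, and $M$ is bounded in every $L^p$, $p<\infty$, on these cylinders. By H\"older's and Sobolev's inequalities, $\|y\|_{H^1}\lesssim\varrho$ on all of $\{|x'|<4,\ |x_d|<1.4\}$.

Finally we apply \eqref{eq:trace} to $|y|^2$ times a cutoff which is supported in this cylinder and equals $1$ on $T_p$. Using $|\Div F|\lesssim|M|$ and the same two inequalities, we obtain $\int_{\partial U\cap T_p}|y|^2\lesssim\varrho^2$.
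\end{proof}

\frenchspacing
\end{document}
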